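\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ve}{\varepsilon}
\newcommand{\oB}{\overline{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Curvature bounds on Morse critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Math. Classification:} 53C20 \ 53C23 \ 57R70}
\maketitle

\section*{Introduction}

A lower bound on sectional curvature limits how complicated a closed manifold can be. The best known statement of this kind is Gromov's theorem \cite{Gro81}: for $n$-manifolds with sectional curvature at least $-1$ and diameter at most $D$, the sum of the Betti numbers over any field is bounded in terms of $n$ and $D$. This sum is only a lower bound for the number of critical points of a Morse function, and so two questions remain. Can every such manifold be assembled from a bounded number of handles? Is the same true of orbifolds? All manifolds and orbifolds below are connected.

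Several partial answers are known. For simply connected manifolds of dimension at least six, a bound follows from Gromov's theorem and Smale's minimal Morse functions \cite{Sma62}. If the volume is bounded below there are only finitely many diffeomorphism types, by \cite{GPW90} and, in dimension four, \cite{PW20}. For orbifolds with a lower volume bound, finiteness is known up to orbifold homeomorphism \cite{Har16}. Without further hypotheses, Weiss \cite{Wei96} showed that the manifold is \emph{dominated} by a complex with a bounded number of cells. As far as we know, the general question has remained open even in the weak form that asks for a homotopy equivalent complex with a bounded number of cells.

Sections \ref{sec:orb} and \ref{sec:comp} review the facts we need about orbifolds and Alexandrov spaces. Section \ref{sec:caps} contains the comparison argument on which everything rests, and uses it to produce concave functions. In Section \ref{sec:max} we pass from maxima of smooth functions to Morse functions. Sections \ref{sec:loc} and \ref{sec:count} answer both questions as follows.

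\smallskip

\noindent\textbf{Main Theorem 1:} \textit{For each $n$ and $D$ there is a number $N(n,D)$ such that every closed Riemannian $n$-manifold with sectional curvature at least $-1$ and diameter at most $D$ has a Morse function with at most $N(n,D)$ critical points. For nonnegative sectional curvature the bound depends only on $n$.}

\smallskip

\noindent\textbf{Main Theorem 2:} \textit{The same holds for closed Riemannian $n$-orbifolds, with no restriction on their isotropy groups. In particular, closed orientable orbifolds that share a Laplace spectrum and a lower bound on sectional curvature have Morse functions with a uniformly bounded number of critical points.}

\smallskip

\noindent Sectional curvature cannot be replaced by Ricci curvature in Main Theorem 1, because Betti numbers are then unbounded \cite{SY89}. Our proof is by compactness and gives no explicit value for $N(n,D)$.

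The starting point is Stanhope's bound on the number of isolated singular points of an orbifold \cite{Sta05}. Such points are critical for every distance function. Following Grove and Petersen \cite{GP88}, she shows that two of them cannot be close together, since most of the orbifold would then lie in thin cones of directions nearly perpendicular to the segments joining them, and these cones have too little volume. We use the same mechanism to separate the critical points of a function that we construct. Having no lower volume bound, we count directions instead of measuring volume. When critical points do come close together the outcome is then no longer a contradiction, but an increase in the dimension of a rescaled limit space.

The argument has two parts. First we cover a limit space by strictly concave functions and take their maximum. On a nearby orbifold this confines the critical points to a bounded number of small clusters. Then we magnify each cluster and repeat, which can happen at most $n$ times.

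The concave functions are those of Perelman \cite{Per94} and Kapovitch \cite{Kap02}, and covers by their superlevel sets appear in \cite{MY19}. Rescaling to raise the dimension is due to Shioya and Yamaguchi \cite{ShY00}. Yamaguchi \cite{Yam12} used it to reprove Gromov's theorem, and Fujioka \cite{Fuj18} to bound the number of extremal subsets. Morse theory for minima of smooth functions is developed in \cite{GR97}. What we add is a way to carry a single function through all the rescalings without creating critical points between one scale and the next.

\section{Smooth Functions on Orbifolds}\label{sec:orb}

This section fixes conventions and records an approximation lemma. A reader interested only in manifolds may take all local groups to be trivial.

As in \cite{Sta05}, a Riemannian $n$-orbifold is modelled on quotients of Riemannian $n$-manifolds by finite groups of isometries with fixed point sets of codimension at least two. We do not require orientability. A function is smooth if its lifts to charts are smooth, and gradients and Hessians are computed in charts. It is a \emph{Morse function} if all critical points of its lifts are nondegenerate. We write $\Hess f\le\lambda$ when all eigenvalues of the Hessian are at most $\lambda$.

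A \emph{segment} is a minimizing path of unit speed. Segments lift locally to geodesics. Each point $z$ has a chart whose group fixes the lift of $z$. Hence on a small enough ball about $z$ the function $d(z,\cdot)^2$ is smooth and has Hessian at least $1$.

\begin{defn}
A locally Lipschitz function $f$ on an open subset of a geodesic space is $\lambda$-concave if $f(\gamma(t))-\lambda t^2/2$ is concave for every segment $\gamma$ in its domain.
\end{defn}

A minimum of finitely many $\lambda$-concave functions is $\lambda$-concave. In an orbifold chart, the geodesics that miss the singular set are dense, and they project to locally minimizing paths. So the lift of a $\lambda$-concave function is $\lambda$-concave, and for smooth functions the condition means $\Hess f\le \lambda$. If $f$ is smooth and $2C$-concave on an open set containing a segment from $x$ to $y$, then
\begin{equation}\label{taylor}
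f(y)\le f(x)+|\nabla f(x)|\,d(x,y)+C\,d(x,y)^2 .
\end{equation}

\begin{lemma}\label{smooth}
Let $f$ be locally $L$-Lipschitz on an open subset $U$ of a Riemannian orbifold, let $K\subset U$ be compact, and let $\eta>0$. Near $K$ there is a smooth function $\tilde f$ with $|\tilde f-f|\le\eta$ and $|\nabla\tilde f|\le L+1$. If $f$ is $\lambda$-concave we may also require $\Hess\tilde f\le\lambda+1$.
\end{lemma}

\begin{proof}
For manifolds these are properties of the Riemannian convolution of Greene and Wu \cite{GW79}, which averages $f\circ\exp_x$ against a radial kernel of small support. This operation commutes with isometries, so it descends from charts to the orbifold.
\end{proof}

In particular, between two concentric balls there is a smooth cutoff function whose gradient is bounded in terms of the two radii alone.

\section{Comparison Geometry Background}\label{sec:comp}

By an \emph{Alexandrov space} we mean a complete, finite dimensional one with curvature at least $-1$. A complete $n$-orbifold with sectional curvature at least $-1$ is such a space \cite{Bor93}. We use the following standard facts, for which see \cite{BGP92} and \cite[Chapter 10]{BBI01}.

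\begin{itemize}
\item[(A1)] A sequence of pointed Alexandrov spaces of dimension at most $n$ has a subsequence converging in the Gromov--Hausdorff sense to an Alexandrov space of dimension at most $n$. If the spaces are rescaled by factors tending to infinity, the limit has nonnegative curvature.
\item[(A2)] Toponogov's theorem holds, both for hinges and as monotonicity of comparison angles. The function $d(q,\cdot)$ is $(\coth\ell)$-concave where it exceeds $\ell$. Segments do not branch.
\item[(A3)] In a space of dimension $k\ge1$, the space of directions $\Sigma_a$ at a point $a$ is compact and the directions of segments are dense in it. There is $c_a>0$ such that for $0<\ve\le1$, every $\ve$-dense subset of $\Sigma_a$ has at least $c_a\ve^{1-k}$ elements.
\item[(A4)] Let $z$ be an interior point of a segment in a space of dimension at most $k$. Then $\Sigma_z$ is a spherical suspension whose poles are the two directions of the segment. For $0<\ve\le1$, an $\ve$-separated subset of its equator has at most $C_k\ve^{2-k}$ elements. In dimension one the equator is empty.
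\end{itemize}

When $X_i\to X$ and $a,q\in X$, we write $a_i$, $q^i$ for points of $X_i$ converging to them. Since segments do not branch, an interior piece of a segment of $X$ is the only segment between its ends, and so it is a limit of segments of $X_i$. Therefore a limit of uniformly Lipschitz $\lambda_i$-concave functions is $\lambda$-concave if $\lambda_i\to\lambda$.

\section{Obtaining Concave Functions}\label{sec:caps}

We begin with our replacement for the cone volume estimate in \cite[Lemma 7.2]{Sta05}. It says that a short segment can be nearly perpendicular to a large family of directions only if there is an extra dimension to hold it. The count used in the proof is Perelman's \cite{Per94}.

\begin{lemma}\label{detect}
Let $X$ be an Alexandrov space of dimension $k\ge1$ and let $a\in X$. There are points $q_1,\dots,q_m$ and numbers $r>0$ and $0<c<1$, with $d(a,q_\alpha)>2r$, such that the following hold.
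\begin{enumerate}
\item For $x\in B(a,r)$ we have $\min_\alpha\bigl(d(q_\alpha,x)-d(q_\alpha,a)\bigr)\le-\frac12 d(a,x)$.
\item Let $X_i\to X$ be Alexandrov spaces of bounded dimension. Let $\gamma_i\subset B(a_i,r)$ be segments of lengths $\delta_i>0$ with $\delta_i\to0$, along which each $d(q^i_\alpha,\cdot)$ has oscillation at most $c\delta_i$. Then every limit of the spaces $\delta_i^{-1}X_i$, based at points of $\gamma_i$, has dimension greater than $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ve<\pi/4$ so small that $c_a\ve^{1-k}>C_k(\ve/4)^{2-k}$, and set $c=\ve/8\pi$. Take a maximal $\ve$-separated family of directions of segments at $a$. It is $\ve$-dense, so its cardinality $m$ is at least $c_a\ve^{1-k}$. Pick points $q_\alpha$ on these segments so close to $a$ that the comparison angle between any two of them at $a$ exceeds $\ve/2$. For small $r$ the same is true at every point of $\oB(a,r)$.

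A segment from $a$ to $x$ makes an angle less than $\pi/4$ with one of the chosen directions. The hinge theorem then gives (1) when $r$ is small.

For (2), let $z_i$ be the midpoint of $\gamma_i$ and let $(Y,z)$ be a limit of $(\delta_i^{-1}X_i,z_i)$. After passing to a subsequence, the $\gamma_i$ converge to a segment of length one with midpoint $z$, and segments from $z_i$ to $q_\alpha^i$ converge to rays $\zeta_\alpha$. By monotonicity of comparison angles, the initial directions $\xi_\alpha$ of these rays are $\ve/2$-separated.

Let $x$ be either end of the limit segment and $v$ the direction from $z$ to $x$. The oscillation bound and the triangle inequality give $d(x,\zeta_\alpha(t))\ge t-c$. Since $Y$ has nonnegative curvature, for $t\ge c$ we get
\[
(t-c)^2\le t^2+\tfrac14-t\cos\angle(\xi_\alpha,v).
\]
Letting $t\to\infty$ yields $\cos\angle(\xi_\alpha,v)\le2c$. This holds for both poles of $\Sigma_z$, so each $\xi_\alpha$ lies within $\pi c=\ve/8$ of the equator. The equator thus contains $m$ points that are $\ve/4$-separated. By (A4) and the choice of $\ve$, the dimension of $Y$ exceeds $k$.
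\end{proof}

Both conclusions persist when $r$ is decreased. With the same notation, put $\rho_\alpha=d(q_\alpha,\cdot)-d(q_\alpha,a)$ and
\[
g=\sum_{\alpha=1}^m(\rho_\alpha-A\rho_\alpha^2)+4m\min_\alpha\rho_\alpha .
\]
If $X_i\to X$, define $\rho^i_\alpha$ and $g^i$ by the same formulas, using $a_i$ and $q^i_\alpha$.

\begin{lemma}\label{cap}
For suitable $A$, and after decreasing $r$, the following hold.
\begin{enumerate}
\item On $B(a,r)$ the function $g$ is $(-1)$-concave and satisfies $g\le-d(a,\cdot)$. Also $g(a)=0$.
\item For large $i$ the functions $g^i$ are $C$-Lipschitz and $C$-concave on $B(a_i,r)$, with $C$ independent of $i$, and they converge to $g$.
\item Let $x,y\in B(a_i,r)$ and $e,e'\ge0$. If $g^i(y)-g^i(x)\le e'$ and $\rho^i_\alpha(y)-\rho^i_\alpha(x)\ge-e$ for all $\alpha$, then $\rho^i_\alpha(y)-\rho^i_\alpha(x)\le2e'+11me$ for all $\alpha$.
\end{enumerate}
\end{lemma}

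\begin{proof}
By (A2) there is $C_0>0$ such that the $\rho_\alpha$ and $\rho^i_\alpha$ are $C_0$-concave on the balls of radius $r$. Choose $A$ with $2Ac^2\ge6mC_0+1$, and decrease $r$ so that $r\le1/4A$. Then the derivative of $t-At^2$ lies in $[\frac12,\frac32]$ for $|t|\le r$. Along a segment we have, in the sense of distributions,
\begin{equation}\label{second}
g''\le6mC_0-2A\sum_\alpha(\rho_\alpha')^2 ,
\end{equation}
and similarly for $g^i$. This gives (2).

At a point of a segment in $B(a,r)$ where all $\rho_\alpha$ are differentiable, some $|\rho_\alpha'|$ is at least $c$. Otherwise Lemma \ref{detect}(2), applied with $X_i=X$ to subsegments shrinking to that point, would contradict (A1). Hence \eqref{second} gives $g''\le-1$. By Lemma \ref{detect}(1) we have $g\le(m-2m)\,d(a,\cdot)$, which completes (1).

For (3), let $\Delta_\alpha=\rho^i_\alpha(y)-\rho^i_\alpha(x)$, and assume $\Delta_\alpha\ge0$ for the index in question. The mean value theorem gives $e'\ge\frac12\Delta_\alpha-\frac32me-4me$.
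\end{proof}

\section{Maxima of Smooth Functions}\label{sec:max}

Our construction produces functions with corners. In this section we describe their critical points and show how to round the corners off.

A function $F$ on an open subset of an orbifold is \emph{of max type} if it is locally of the form $\max_{j\in J}h_j$, with $J$ finite and each $h_j$ smooth. An index $j$ is \emph{$s$-active} at $x$ if $h_j(x)\ge F(x)-s$, and \emph{active} if this holds with $s=0$. A \emph{weight} is a vector $\theta=(\theta_j)$ of nonnegative numbers with sum one.

Let $\partial F(x)$ be the convex hull of the gradients $\nabla h_j(x)$ of the active indices. Its support function is the directional derivative of $F$, so it does not depend on the choice of the $h_j$. We call $x$ \emph{critical} if $0\in\partial F(x)$.

\begin{defn}
A critical point $x$ is simple if near $x$ we can write $F=\max_{j\in J}h_j$, with all indices active at $x$, in such a way that every weight $\theta$ with $\sum\theta_j\nabla h_j(x)=0$ has all entries positive and makes $\sum\theta_j\Hess h_j(x)$ negative definite.
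\end{defn}

At a simple critical point the vectors $\nabla h_j(x)$ are affinely independent, so $\theta$ is unique. Indeed, an affine relation among them would let us vary $\theta$ until one entry vanished.

\begin{prop}\label{morse}
Let $F$ be a function of max type on a closed orbifold $O$. If $F$ has $N$ critical points and all are simple, then $O$ has a Morse function with $N$ critical points.
\end{prop}

\begin{proof}
Take a finite partition of unity $\{\psi_l\}$ such that $F$ has a fixed representation as a maximum near the support of each $\psi_l$. Arrange that near each critical point one $\psi_l$ equals $1$, with the representation given by the definition of a simple critical point. For the $l$-th representation put
\[
S_{l,\ve}=\ve\log\sum_j e^{h_j/\ve},\qquad F_\ve=\sum_l\psi_lS_{l,\ve}.
\]
Then $S_{l,\ve}-F=O(\ve)$ and $\nabla S_{l,\ve}=\sum_j\theta_j\nabla h_j$, where $\theta_j=e^{(h_j-S_{l,\ve})/\ve}$ is a weight that concentrates on the nearly active indices. Since
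\[
\nabla F_\ve=\sum_l\psi_l\nabla S_{l,\ve}+\sum_l(S_{l,\ve}-F)\nabla\psi_l ,
\]
every limit of critical points of $F_\ve$, as $\ve\to0$, is a critical point of $F$.

Let $x_0$ be a critical point of $F$, with weight $\theta^0$, and work in a chart whose group fixes the lift of $x_0$. The critical points of $F_\ve$ near $x_0$ correspond to the solutions $(x,\theta,t)$ of
\begin{equation}\label{system}
\sum_j\theta_j\,dh_j(x)=0,\qquad h_j(x)-\ve\log\theta_j=t\quad(j\in J),\qquad\sum_j\theta_j=1 .
\end{equation}
By uniqueness of $\theta^0$, these solutions tend to $(x_0,\theta^0,F(x_0))$ as $\ve\to0$.

We claim the linearization of \eqref{system} at that point, for $\ve=0$, is invertible. With $H=\sum\theta^0_j\Hess h_j(x_0)$, its kernel is given by
\[
H\dot x+\sum_j\dot\theta_j\,dh_j=0,\qquad dh_j(\dot x)=\dot t,\qquad\sum_j\dot\theta_j=0 .
\]
Averaging the middle equations with $\theta^0$ gives $\dot t=0$. Evaluating the first equation on $\dot x$ then gives $H(\dot x,\dot x)=0$, so $\dot x=0$. Affine independence gives $\dot\theta=0$.

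By the implicit function theorem, \eqref{system} has exactly one nearby solution for small $\ve$, and the linearization there is invertible. For $\ve>0$ the last two groups of equations determine $(\theta,t)$ smoothly from $x$, and eliminating these variables turns the linearization into $\Hess F_\ve$. So $F_\ve$ has exactly one critical point near $x_0$, and it is nondegenerate.
\end{proof}

\section{Locating the Critical Points}\label{sec:loc}

We now set up the induction and carry out its first half, which confines the critical points to finitely many clusters. For pointed orbifolds $(O_i,o_i)$ write $B_i(t)=B(o_i,t)$.

\begin{defn}\label{adm}
An admissible sequence of rank $k$ consists of complete pointed $n$-orbifolds $(O_i,o_i)$ with sectional curvature at least $-1$, converging to a space $(X,o)$ of dimension $k\ge1$, together with numbers $R,s>0$, a finite set $J_0$, and smooth functions $h^i_j$ on $B_i(5R)$ for $j\in J_0$. Writing $F_i=\max_jh^i_j$, we require:
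\begin{itemize}
\item[(a)] The $h^i_j$ and their gradients are uniformly bounded, and $\Hess h^i_j\le\ve_i$ with $\ve_i\to0$.
\item[(b)] If $x\in B_i(5R)\setminus B_i(R)$ and the weight $\theta$ is supported on indices that are $s$-active at $x$, then $|\sum\theta_j\nabla h^i_j(x)|\ge s$.
\end{itemize}
\end{defn}

Fix such a sequence. After passing to a subsequence, the $h^i_j$ converge to $0$-concave functions $h_j$ on $B(o,5R)$. Let $F=\max_jh_j$, and choose $L\ge1$ so that $F$ is $(L-1)$-Lipschitz on $B(o,2R)$.

For $a\in\oB(o,R)$, Lemma \ref{cap} provides a function $g_a$ on a ball $B(a,4r_a)$, where we may assume $4r_a<R$. The function $Lg_a+F(a)+r_a/2$ exceeds $F$ near $a$, and it is at most $F-r_a/2$ outside $B(a,r_a)$. By compactness we can choose finitely many centers $a$, and $\tau>0$, so that at each point of $\oB(o,R)$ one of these functions exceeds $F$ by $\tau$. We take $\tau\le r_a/2$ for each chosen center. Call the chosen centers \emph{caps}, and let $J$ be the disjoint union of $J_0$ and the set of caps.

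Let $\chi_i$ be cutoff functions with uniformly bounded gradients, equal to $1$ on $B_i(3R)$ and supported in $B_i(4R)$. We shift all our functions by constants $t=(t_j)_{j\in J}$, taken so small that
\[
|t_j|\le\tfrac1{10}\min(\tau,s),\qquad|t_j|\,|\nabla\chi_i|\le\tfrac s{10}.
\]
On $B(o,2R)$ put $u_j=h_j+t_j$ for $j\in J_0$, and put $u_a=Lg_a+F(a)+r_a/2+t_a$ on $B(a,4r_a)$ for each cap $a$. Let $G=\max_{j\in J}u_j$, the maximum being over the functions defined at the given point. A cap $a$ can be active only in $B(a,r_a)$.

Suppose $I\subset J$ contains a cap. Call $x$ an \emph{$I$-point} if
\begin{itemize}
\item $x\in B(a,r_a)$ for every cap $a\in I$,
\item the $u_j$ with $j\in I$ have a common value at $x$, and
\item $\sum\theta_ju_j$ has a local maximum at $x$ for some weight $\theta$ with support $I$.
\end{itemize}

\begin{lemma}\label{generic}
There is at most one $I$-point for each $I$. For almost every $t$, no $u_j$ with $j\notin I$ takes the common value at an $I$-point.
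\end{lemma}

\begin{proof}
Suppose $x\ne y$ are $I$-points, and let $\theta$ be a weight for $x$. A segment from $x$ to $y$ lies in $B(a,2r_a)$ for every cap $a\in I$, so $\sum\theta_ju_j$ is strictly concave along it. Hence the common value at $y$ is less than that at $x$. Exchanging $x$ and $y$ gives a contradiction.

Fix $I$ and $j\notin I$. The $I$-point and its common value do not depend on $t_j$. So the set of exceptional $t$ meets each line parallel to the $t_j$-axis at most once. This set is measurable. Indeed, by concavity a local maximum is a maximum on a ball of fixed radius, so the defining conditions become closed once $\theta$ is bounded away from zero on $I$ and $x$ is kept away from the boundaries of the balls involved. By Fubini's theorem the set has measure zero.
\end{proof}

Fix such a $t$. Let $P$ be the finite set of points $p$ that are $I$-points for some set $I$ of indices active for $G$ at $p$. By Lemma \ref{generic}, $I$ is then the set $I(p)$ of \emph{all} indices active at $p$.

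Now we lift these functions to $O_i$. Put $u^i_j=h^i_j+t_j\chi_i$ for $j\in J_0$, and define $u^i_a$ like $u_a$, with $g^i_a$ in place of $g_a$. For $\eta>0$ let $u^{i,\eta}_a$ be a smoothing of $u^i_a$ on $B(a_i,3r_a)$ with error at most $\eta$, as in Lemma \ref{smooth}. For $j\in J_0$ let $u^{i,\eta}_j=u^i_j$. Set
\[
G^{i,\eta}=\max_{j\in J}u^{i,\eta}_j .
\]
For large $i$ and small $\eta$, a cap $a$ can be $\tau/2$-active only in $B(a_i,2r_a)$, and an index in $J_0$ can be $\tau/2$-active only outside $B_i(R)$. Thus $G^{i,\eta}$ is of max type on $B_i(5R)$ and equals $F_i$ outside $B_i(4R)$. All the $u^{i,\eta}_j$ have uniformly bounded gradients, and on $B_i(3R)$ their Hessians are uniformly bounded above.

\begin{lemma}\label{limit}
Along some subsequence, let $\eta_i\to0$ and $x_i\in B_i(5R)$. Let $\theta$ be a weight such that each index in its support is $o(1)$-active for $G^{i,\eta_i}$ at $x_i$, and such that $\sum\theta_j\nabla u_j^{i,\eta_i}(x_i)\to0$. Then a subsequence of the $x_i$ converges to a point $p\in P$, and the support of $\theta$ is $I(p)$.
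\end{lemma}

\begin{proof}
Let $I$ be the support of $\theta$, and suppose first that $I\subset J_0$. For large $i$ we then have $x_i\notin B_i(R)$, the indices in $I$ are $s$-active for $F_i$ at $x_i$, and $|\sum\theta_j\nabla h^i_j(x_i)|\le s/10+o(1)$. This contradicts (b).

So $I$ contains a cap, and a subsequence of the $x_i$ converges to a point $p\in B(o,2R)$ at which all indices in $I$ are active. Let $U=\sum\theta_ju_j$. Passing to the limit in \eqref{taylor} gives $U(y)\le U(p)+C\,d(p,y)^2$ for $y$ near $p$. Since $U$ is concave along segments, it has a local maximum at $p$. Thus $p$ is an $I$-point, so $p\in P$ and $I=I(p)$.
\end{proof}

The lemma also applies to a convergent sequence of weights, because the gradients are bounded. We draw two consequences.

First, there are $\sigma,r>0$ such that for $p\in P$, large $i$, small $\eta$, $x\in B(p_i,2r)$, and any weight $\theta$ on $I(p)$,
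\begin{equation}\label{full}
\Bigl|\sum\theta_j\nabla u^{i,\eta}_j(x)\Bigr|\le\sigma\quad\Longrightarrow\quad\theta_j\ge\sigma\ \text{ for all }j\in I(p).
\end{equation}
If not, take counterexamples with $\sigma,r,\eta\to0$ and $i\to\infty$. The points converge to some $p\in P$, and the weights subconverge to a weight whose support is a proper subset of $I(p)$. This contradicts Lemma \ref{limit}.

Before stating the second consequence we shrink $r$. For each $p\in P$ choose a cap $a(p)\in I(p)$. Let $Q_p$ consist of the points $q_\alpha$ that define $g_{a(p)}$, together with the points given by Lemma \ref{detect} at $p$. Choose a constant $C$, and then decrease $r$, so that:
\begin{itemize}
\item The balls $\oB(p,5r)$ are disjoint. Each lies in $B(o,2R)$, in $B(a,r_a)$ for every cap $a\in I(p)$, and in the ball given by Lemma \ref{detect} at $p$. Only indices in $I(p)$ are active on it.
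\item For large $i$, the functions $u^i_j$ and $u^{i,\eta}_j$ with $j\in I(p)$, and $d(q^i,\cdot)$ with $q\in Q_p$, are $2C$-concave on $B(p_i,4r)$.
\item $Cr\le\frac18$.
\end{itemize}
Lemma \ref{limit} now gives $\sigma'>0$ such that for large $i$ and small $\eta$,
\begin{equation}\label{away}
\operatorname{dist}\bigl(0,\partial G^{i,\eta}(x)\bigr)\ge\sigma'\qquad\text{for }x\in B_i(5R)\setminus\bigcup_{p\in P}B(p_i,r/4).
\end{equation}

Finally we choose a center for each cluster. The next lemma concerns the unsmoothed functions, which will let us pick $\eta$ afterwards.

\begin{lemma}\label{center}
Let $p\in P$ and $I=I(p)$. For large $i$ there are points $z_i\to p$ and weights $\theta^i$ on $I$, with all entries at least $\sigma$, such that the $u^i_j$ with $j\in I$ have a common value at $z_i$. Moreover the functions $v^i_j=u^i_j-u^i_j(z_i)$ satisfy
\begin{equation}\label{centereq}
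\min_{j\in I}v^i_j\le0,\qquad\sum_{j\in I}\theta^i_jv^i_j\le C\,d(z_i,\cdot)^2\qquad\text{on }B(p_i,2r).
\end{equation}
\end{lemma}

\begin{proof}
Some convex combination of the $u_j$, $j\in I$, is strictly concave on $B(p,5r)$ and has a local maximum at $p$. So $p$ is the only maximum point of $\min_Iu_j$ on $\oB(p,2r)$. Hence the maximum points of $\min_Iu^{i,\eta}_j$ on $\oB(p_i,2r)$ tend to $p$ as $i\to\infty$ and $\eta\to0$. In particular they are interior.

At such a point, a convex combination of the gradients of the functions attaining the minimum vanishes. Otherwise some direction would increase all of them. By \eqref{full} all entries of this weight are at least $\sigma$, so all the functions attain the minimum. Together with \eqref{taylor}, this proves the statement for the smoothed functions. Now fix $i$ and let $\eta\to0$ along a subsequence for which the points and weights converge.
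\end{proof}

\section{Bounds on Critical Points}\label{sec:count}

In this section we find the size of each cluster, magnify it, and complete the induction. We keep the notation of Section \ref{sec:loc}.

Fix $p\in P$, write $I=I(p)$ and $a=a(p)$, and let $m$ and $c$ be the constants belonging to $g_a$. On $B(p_i,4r)$ define
\[
b_i=\min\Bigl(\ \min_{j\in I}v^i_j,\ \ \min_{q\in Q_p}\bigl(d(q^i,\cdot)-d(q^i,z_i)\bigr)\Bigr).
\]
These functions are uniformly Lipschitz and $2C$-concave, and $b_i(z_i)=0$. By Lemma \ref{detect}(1), their limit $b$ satisfies
\begin{equation}\label{cone}
b\le-\tfrac12d(p,\cdot)\quad\text{on }B(p,2r).
\end{equation}
Put $\beta=c/(6\sigma^{-1}+22m+2)$, so that $\beta<\frac12$. We measure the size of the cluster by
\[
\delta_i=\max\bigl\{d(z_i,x):\ x\in\oB(z_i,r),\ \ b_i(x)\ge-\beta\,d(z_i,x)\bigr\}.
\]

\begin{lemma}\label{scale}
We have $\delta_i\to0$. If $\delta_i>0$ for all $i$, then every limit of $(\delta_i^{-1}O_i,z_i)$ has dimension greater than $k$.
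\end{lemma}

\begin{proof}
The first statement follows from \eqref{cone}. For the second, let $x_i$ attain the maximum, and let $y$ lie on a segment $\gamma_i$ from $z_i$ to $x_i$. Since $b_i$ is $2C$-concave, for large $i$ we have
\[
b_i(y)\ge-\beta\delta_i-C\delta_i^2\ge-2\beta\delta_i .
\]
The same lower bound holds for each function in the minimum defining $b_i$. The second inequality in \eqref{centereq} then gives
\[
\theta^i_av^i_a(y)\le C\delta_i^2+2\beta\delta_i\le3\beta\delta_i .
\]
As $L\ge1$, it follows that $g^i_a(y)-g^i_a(z_i)\le3\beta\delta_i/\sigma$.

Apply Lemma \ref{cap}(3) with $e=2\beta\delta_i$ and $e'=3\beta\delta_i/\sigma$. For the points $q_\alpha$ defining $g_a$ we obtain
\[
-2\beta\delta_i\le d(q^i_\alpha,y)-d(q^i_\alpha,z_i)\le(6\sigma^{-1}+22m)\beta\delta_i .
\]
So each $d(q^i_\alpha,\cdot)$ has oscillation at most $c\delta_i$ along $\gamma_i$, and Lemma \ref{detect}(2) applies.
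\end{proof}

Pass to a subsequence so that for each $p\in P$ either $\delta_i>0$ for all $i$, or $\delta_i=0$ for all $i$. In the second case call $p$ \emph{terminal}. For terminal $p$ we redefine $\delta_i$ to be a positive number tending to zero, so small that $d(z_i,\cdot)^2$ is smooth with Hessian at least $1$ on $B(z_i,10\delta_i)$. In both cases
\begin{equation}\label{decay}
b_i(x)<-\beta\,d(z_i,x)\qquad\text{when }\delta_i<d(z_i,x)\le r .
\end{equation}

We can now fix the smoothing. Let $\eta_i$ be the least of the numbers $\delta_i^2$ over $p\in P$. For each $p$ put $\tilde v^i_j=u^{i,\eta_i}_j-u^i_j(z_i)$, and let $\tilde b_i$ be a smoothing of $b_i$ with error at most $\eta_i$. Take cutoff functions $\psi_i$ with uniformly bounded gradients, equal to $1$ on $B(z_i,r/2)$ and supported in $B(z_i,r)$.

Let $G_i^*$ be obtained from $G^{i,\eta_i}$ by adding $\kappa\psi_i\tilde b_i$ near each $p\in P$. Here $\kappa\in(0,1)$ is independent of $i$, and so small that the gradients of the added terms have length less than $\min(\sigma',\sigma/4)$. By \eqref{away}, for large $i$ all critical points of $G^*_i$ lie in the balls $B(z_i,r/2)$. On such a ball $G^*_i$ is, up to a constant,
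\[
\max_{j\in I}w^i_j,\qquad\text{where } w^i_j=\tilde v^i_j+\kappa\tilde b_i .
\]
The purpose of the added term is to make this function uniformly noncritical at all scales between $\delta_i$ and $r/2$.

\begin{lemma}\label{annulus}
Let $s_1=\frac14\min(\kappa\beta,\sigma)$ and let $i$ be large. Suppose that $\delta_i<d(z_i,x)\le r/2$, and that $\theta$ is a weight on $I$ supported on indices that are $s_1\delta_i$-active for $\max_Iw^i_j$ at $x$. Then $|\sum\theta_j\nabla w^i_j(x)|\ge s_1$.
\end{lemma}

\begin{proof}
Suppose this fails for infinitely many $i$, at points $x_i$ with weights $\theta(i)$. Write $d_i=d(z_i,x_i)$ and $W_i=\sum\theta_j(i)w^i_j$.

We have $|\sum\theta_j(i)\nabla\tilde v^i_j(x_i)|\le s_1+\sigma/4\le\sigma$. By \eqref{full}, every index of $I$ is in the support of $\theta(i)$, and is therefore $s_1\delta_i$-active. The first inequality in \eqref{centereq} now gives $\tilde v^i_j(x_i)\le s_1\delta_i+\eta_i$ for all $j\in I$. Hence
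\begin{equation}\label{values}
W_i(x_i)\le s_1\delta_i+2\eta_i+\kappa b_i(x_i),\qquad W_i(z_i)\ge-2\eta_i .
\end{equation}
Pass to a subsequence along which $d_i\to d$ and the points and weights converge.

Suppose $d=0$. Apply \eqref{taylor} to $W_i$ along a segment from $x_i$ to $z_i$, and use \eqref{decay} and \eqref{values}. With $C'$ independent of $i$, we get
\[
\kappa\beta d_i\le s_1\delta_i+s_1d_i+4\eta_i+C'd_i^2\le\tfrac12\kappa\beta d_i+(4+C')d_i^2 .
\]
This is impossible for large $i$.

Suppose $d>0$, and let $x$ and $W$ be the limits of $x_i$ and $W_i$. The limit functions $u_j$ are $0$-concave, so $W$ is $2\kappa C$-concave. Also $W(p)=0$, and $W(x)\le-\kappa d/2$ by \eqref{cone} and \eqref{values}. Passing to the limit in \eqref{taylor} shows that the derivative of $W$ at $x$, along a segment to $p$, is at most $s_1$. Therefore
\[
0\le-\tfrac12\kappa d+s_1d+\kappa Cd^2\le\kappa d\bigl(-\tfrac12+\tfrac18+\tfrac1{16}\bigr)<0,
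\]
which is again a contradiction.
\end{proof}

\begin{prop}\label{induct}
Every admissible sequence has a subsequence along which there are functions $F_i'$ of max type on $B_i(5R)$, equal to $F_i$ outside $B_i(4R)$, whose critical points are all simple and are bounded in number independently of $i$.
\end{prop}

\begin{proof}
We use descending induction on the rank $k\le n$, and assume the statement for all ranks greater than $k$. Construct $G^*_i$ as above. It equals $F_i$ outside $B_i(4R)$. By Lemma \ref{annulus}, its critical points lie in the balls $\oB(z_i,\delta_i)$, of which there is one for each $p\in P$. We will modify $G^*_i$ separately in each of the disjoint balls $B(z_i,8\delta_i)$.

Suppose $p$ is not terminal. By Lemma \ref{scale} and (A1), this can happen only when $k<n$. After passing to a subsequence, the orbifolds $(\delta_i^{-1}O_i,z_i)$ converge to a space of dimension greater than $k$. Their sectional curvature is at least $-\delta_i^2$. On the ball of radius $10$ in the rescaled metric, the functions $\delta_i^{-1}w^i_j$ are uniformly bounded, have uniformly bounded gradients, and have Hessians at most $O(\delta_i)$. By Lemma \ref{annulus} they satisfy condition (b) of Definition \ref{adm}, with $R=2$ and $s=s_1$.

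These data form an admissible sequence of higher rank. Apply the inductive hypothesis and scale back. This changes $G^*_i$ only in $B(z_i,8\delta_i)$, and leaves a bounded number of critical points in $B(z_i,10\delta_i)$, all of them simple.

Suppose $p$ is terminal. Fix a smooth function $\varphi$ that equals $1$ on $[0,4]$ and $0$ on $[7,\infty)$. Subtract from $G_i^*$, and from each $w^i_j$, the function
\[
\kappa'\,\delta_i^{-1}\,\varphi\bigl(d(z_i,\cdot)/\delta_i\bigr)\,d(z_i,\cdot)^2 .
\]
Here $\kappa'>0$ is independent of $i$, and so small that the gradient of this function has length less than $s_1$. The active indices do not change. By Lemma \ref{annulus}, the critical points near $z_i$ still lie in $\oB(z_i,\delta_i)$.

On $B(z_i,4\delta_i)$ each modified $w^i_j$ has Hessian at most $C'-\kappa'/\delta_i$, which is negative for large $i$. At a critical point, any weight that annihilates the modified gradients satisfies $|\sum\theta_j\nabla\tilde v^i_j|\le s_1+\sigma/4\le\sigma$. By \eqref{full} all its entries are positive. Thus every index of $I$ is active and the critical point is simple. There is at most one such point: two of them would be joined by a segment in $B(z_i,4\delta_i)$, and strict concavity would make the common value at each smaller than the common value at the other, as in Lemma \ref{generic}.

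Since $P$ is finite, we may treat its points one after another, passing to a subsequence each time. This produces $F_i'$.
\end{proof}

Both main results follow from this proposition.

\medskip

\noindent\textbf{Main Theorem 1:} \textit{For each $n$ and $D$ there is a number $N(n,D)$ such that every closed Riemannian $n$-manifold with sectional curvature at least $-1$ and diameter at most $D$ has a Morse function with at most $N(n,D)$ critical points. For nonnegative sectional curvature the bound depends only on $n$.}

\begin{proof}
Suppose there is no such number. Then there are manifolds $O_i$ satisfying the hypotheses on which every Morse function has at least $i$ critical points. Enlarging a metric preserves the curvature bound, so we may assume that the diameters lie between $1$ and $D+1$. By (A1) a subsequence converges to a compact Alexandrov space, which is not a point and so has positive dimension.

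Take $R=D+2$ and $s=1$, and let $J_0$ have one element, with the zero function. Condition (a) of Definition \ref{adm} is clear, and condition (b) is vacuous because $B_i(R)=O_i$. Propositions \ref{induct} and \ref{morse} give Morse functions with a bounded number of critical points on infinitely many of the $O_i$. This is a contradiction.

A metric of nonnegative curvature can be scaled to have diameter one, so in that case $N(n,1)$ is a bound.
\end{proof}

In particular each such manifold has a smooth handle decomposition with at most $N(n,D)$ handles, and is homotopy equivalent to a CW complex with at most $N(n,D)$ cells.

\medskip

\noindent\textbf{Main Theorem 2:} \textit{The same holds for closed Riemannian $n$-orbifolds, with no restriction on their isotropy groups. In particular, closed orientable orbifolds that share a Laplace spectrum and a lower bound on sectional curvature have Morse functions with a uniformly bounded number of critical points.}

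\begin{proof}
Propositions \ref{morse} and \ref{induct} were proved for orbifolds, so the preceding argument applies word for word. By \cite[Theorem 5.4 and Proposition 6.4]{Sta05}, closed orientable orbifolds with the same spectrum and a common lower bound on Ricci curvature have the same dimension and a common upper bound on diameter. After one rescaling, the first statement applies to them.
\end{proof}

At an isolated singular point the isotropy group fixes no nonzero vector, so the gradient of every smooth function vanishes there. Main Theorem 2 therefore contains Stanhope's bound on the number of isolated singular points, in the form without a volume hypothesis that is known from \cite{Fuj18}.

\end{document}
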